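# Decomposition numbers of symmetric groups are PSPACE-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed prime $p\ge5$, computing the $p$-modular decomposition numbers of the symmetric groups is PSPACE-complete. For every odd $p$, these numbers have no combinatorial formula, even with signs, unless $\mathsf{PSPACE}=\mathsf{PP}$. For every $p$, the $p$-Kazhdan–Lusztig polynomials of symmetric groups are PSPACE-hard.

## 1. Introduction

Let $d_p(\lambda,\mu)=[S^\lambda:D^\mu]$ be the multiplicity of a simple module in a Specht module in characteristic $p$. Finding a combinatorial formula for these numbers is a central open problem about the symmetric groups.

Following Pak [Pa], a *combinatorial formula* means membership in $\#\mathsf P$: the number counts objects of polynomial size that can be recognized in polynomial time. A *signed formula* means membership in $\mathsf{GapP}=\#\mathsf P-\#\mathsf P$. This class is closed under exponentially long sums and polynomially long products [FFK]. All inputs are in unary.

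**Previous results.** Formulas are known for special families, such as moving one box (Kleshchev [K1]) and the columns recently found by Hemmer and Turek [HT]. Riche and Williamson [RW2] expressed tilting characters, and hence all decomposition numbers, through $p$-Kazhdan–Lusztig polynomials, for which no combinatorial formula is known.

On the negative side, Williamson [W1] disproved James's conjecture and the expected bounds in Lusztig's conjecture. Speyer [Sp] found the minimal counterexample to James's conjecture. Baine and Tubbenhauer [BT] showed that almost every $p$-canonical basis element differs from the Kazhdan–Lusztig element. These results refute particular formulas but leave room for others. Ikenmeyer, Pak and Panova [IPP] conditionally excluded positive formulas for squares of ordinary characters, which do have signed formulas. I know of no earlier result excluding either kind of formula for $d_p$.

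**New results.**

**Theorem A.** *Fix a prime $p\ge5$. Then $d_p$ is computable in polynomial space, and every problem in $\mathsf{PSPACE}$ can be solved in polynomial time with an oracle for $d_p$. It suffices to query partitions with distinct parts and $|\lambda_i-\mu_i|\le2$ for all $i$.*

**Theorem B.** *Fix an odd prime $p$. If $d_p\in\mathsf{GapP}$, then $\mathsf{PSPACE}=\mathsf{PP}$. If $d_p$ is computable in polynomial time with an oracle from the counting hierarchy $\mathsf{CH}$, then $\mathsf{PSPACE}=\mathsf{CH}$.*

**Theorem C.** *Fix any prime $p$. Evaluating $p$-Kazhdan–Lusztig polynomials of symmetric groups at $1$ is PSPACE-hard under polynomial-time Turing reductions.*

Either conclusion of Theorem B would collapse the counting hierarchy. Some complexity hypothesis is unavoidable, since $\mathsf P=\mathsf{PSPACE}$ would put $d_p$ in $\#\mathsf P$. I do not prove Theorem A for $p=3$, or any lower bound for $d_2$.

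**Method.** Agrawal and Sotirov [AS] replace the reduced words in Deodhar's algorithm [De] by sequences of parabolic subgroups. Geometrically, they replace Bott–Samelson resolutions by Gelfand–MacPherson resolutions. Stalks of the direct image count masks, and the canonical basis is obtained by subtracting lower terms.

We use this idea in characteristic $p$ with very large parabolic blocks, so that the lower terms have an explicit description. We then run the subtraction backwards: the canonical basis determines the multiplicity of the lowest term. That multiplicity is the rank of an Euler class, and we program it to simulate a computation. The use of Euler classes and Schubert calculus to construct intersection forms comes from Williamson [W1, W2].

## 2. A hard rank problem

Fix a prime $p$. Let $\int$ be the linear functional on $\mathbb F_p[y_1,\dots,y_n]$ with $\int y^\gamma=1$ if
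$$\gamma_1+\dots+\gamma_c\le c\quad\text{for all }c,\text{ with equality for }c=n,$$
and $\int y^\gamma=0$ otherwise.

An *instance* consists of integers $\mathbf m=(m_1,\dots,m_n)$, all at least $2$, and an integer $a\ge0$. Put $N=\sum m_c$ and $\delta=a+n-N$. Define a functional on $\mathbb F_p[x,y_1,\dots,y_n]$ by
$$\Lambda(\phi)=[x^a]\int\phi\prod_c(x-y_c)^{m_c}.$$
It vanishes outside degree $\delta$, and
$$\Lambda(x^\alpha y^\beta)=\int y^\beta\prod_c(1-y_c)^{m_c}\qquad\text{if }\alpha+|\beta|=\delta.\tag{1}$$

The *rank* of a functional $\Lambda$ is the rank of the form $(\phi,\psi)\mapsto\Lambda(\phi\psi)$. Pulling back along a surjective ring homomorphism preserves rank. Let $R(\mathbf m,a)$ be the rank of the functional above.

**Proposition 2.1.** *Let $\mathcal L\in\mathsf{PSPACE}$. From an input string one can compute in polynomial time integers $c_i$ and instances $(\mathbf m^{(i)},a^{(i)})$, written in unary and each satisfying $0\le\delta\le n$, such that*
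$$c_0+\sum_i c_iR(\mathbf m^{(i)},a^{(i)})$$
*is positive if the string is in $\mathcal L$ and zero otherwise.*

A *chain tensor* is a function
$$G(\sigma_1,\dots,\sigma_\delta)=\prod_{i<\delta}K_i(\sigma_i,\sigma_{i+1}),$$
where each $\sigma_i$ ranges over a finite alphabet and the $K_i$ are explicit matrices over $\mathbb F_p$. For $I\subseteq\{1,\dots,\delta\}$, let $G_I$ be $G$ viewed as a matrix with rows $(\sigma_i)_{i\in I}$ and columns $(\sigma_i)_{i\notin I}$. Write $G_{\rm odd}$ when $I$ is the set of odd indices.

**Lemma 2.2.** *Given a Boolean circuit for a map $\varphi$ from $\{0,1\}^h$ to itself, one can construct in polynomial time a chain tensor $G$ and an integer $M$ such that $M-\operatorname{rank}G_{\rm odd}$ is the number of cycles of $\varphi$.*

*Proof.* Use a line of bits $d_1,\dots,d_{\delta-1}$, with $d_0=d_\delta=0$. A local update replaces $d_i$ by a function of $d_{i-1},d_i,d_{i+1}$. Three such updates swap adjacent bits. So polynomially many updates compute $\varphi$ and reset all work bits to zero. Their composite has the same number of cycles as $\varphi$.

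Site $i\in\{1,\dots,\delta\}$ will hold copies of $d_{i-1}$ and $d_i$. Let $(\omega_t)_{t\in\mathbb Z}$ be the walk that sweeps back and forth over the sites, with $\omega_t\equiv t\pmod2$. It *crosses bit $i$ at time $t$* if $\{\omega_t,\omega_{t+1}\}=\{i,i+1\}$. Each round trip crosses each bit once at an even time.

Schedule the updates in order, one per round trip, and repeat the schedule with period $2L$, where $L\ge2\delta-2$. Thus at time $2j$ an update $\Gamma_j$, possibly the identity, acts on the bit being crossed.

Let $\theta_i(t)$ be the last time at most $t$ when the walk was at site $i$. Then $0\le t-\theta_i(t)<L$. Call the pairs $(\theta_i(t),\theta_{i+1}(t))$ *admissible*. Their residues modulo $2L$ determine them up to a common translation.

We claim that if all adjacent pairs of $(\theta_1,\dots,\theta_\delta)$ are admissible, then $\theta_i=\theta_i(t)$ for all $i$, where $t=\max_i\theta_i$. This holds at $i=\omega_t$. Suppose it holds at some $i\ge\omega_t$. The walk does not visit $i+1$ during $(\theta_i,t]$, so $\theta_{i+1}<\theta_i$. Admissibility then gives $\theta_{i+1}=\theta_{i+1}(\theta_i)=\theta_{i+1}(t)$. The argument to the left is symmetric.

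A letter at site $i$ is a triple $(\theta_i\bmod2L,\ d_{i-1},d_i)$. Set $K_i=0$ unless the clock pair is admissible. If the walk crosses bit $i$ at time $2j$, the corresponding clock pair occurs at no other time modulo $2L$. For this pair, set $K_i=-1$ if the even site's copy of $d_i$ is obtained from the odd site's copy by $\Gamma_j$, and $K_i=0$ otherwise. For all other admissible pairs, let $K_i$ be the indicator that the two copies agree.

The letters at the odd sites specify a bit string, and so do those at the even sites. The odd clocks agree exactly at the pairs of times $2j-1,2j$, and the even clocks at $2j,2j+1$. After deleting zero rows and columns, $G_{\rm odd}$ therefore has rows and columns indexed by $\mathbb Z/L\times\{0,1\}^{\delta-1}$. Its row $(j,d)$ is
$$e_{(j-1,d)}-e_{(j,\Gamma_jd)}.$$
The corank is the number of components of this functional graph, which is the number of cycles of $\varphi$. Take $M=L2^{\delta-1}$. ∎

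**Lemma 2.3.** *Given a chain tensor $G$ with $\delta$ sites, one can construct in polynomial time an instance with $a+n-N=\delta\le n$ and $R(\mathbf m,a)=\sum_I\operatorname{rank}G_I$.*

*Proof.* Let $q>\delta$ be a power of $p$. We will choose $J$ of polynomial size and put
$$n=qJ+\delta,\qquad m_c=q(M_c-M_{c-1}),\qquad a=\delta+N-n,$$
where $0=M_0<M_1<\dots<M_n$. Let $Q>J$ be a power of $p$. The residues of $M_1,\dots,M_n$ modulo $Q$ can be prescribed freely with all numbers polynomially bounded. Prescribe $M_n\equiv0$.

The product in (1) is a polynomial in the $y_c^q$. So $\Lambda(x^\alpha y^\beta)=0$ unless $\alpha=0$ and $|\beta|=\delta$. Fix such a $\beta$ and put $s_c=\beta_1+\dots+\beta_c$.

*Step 1: a recurrence.* Start with $\Phi_0=1\in\mathbb F_p[w]$. Obtain $\Phi_c$ from $(1-w)^{M_c-M_{c-1}}\Phi_{c-1}$ by deleting the terms $w^j$ with $qj+s_c>c$. Write $\Phi_n=\sum F_jw^j$. Then $\Lambda(y^\beta)=F_J$. Also $F_0=1$ if $s_c\le c$ for all $c$.

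For $1\le j\le J$, let $c_j$ be the last $c$ with $qj+s_c>c$. Write $c_j=qj-1+\tau_j$. Then $0\le\tau_j\le\delta$, and
$$s_{c_j}=s_{c_j+1}=\tau_j.\tag{2}$$
The term $w^j$ is deleted at time $c_j$, and no term of degree at most $j$ is deleted later. Since $(1-w)^{M_n}\equiv1\pmod{w^Q}$, we get
$$[w^j]\,(1-w)^{M_{c_j}}\Phi_n=0.$$

Let $\kappa$ be a power of $p$. Four residues of $M_{c_j}$ give the following instructions, where $F_i=0$ for $i<0$.

| $M_{c_j}\bmod Q$ | Effect | Name |
|---|---|---|
| $0$ | $F_j=0$ | clear |
| $1$ | $F_j=F_{j-1}$ | copy |
| $\kappa$ | $F_j=F_{j-\kappa}$ | keep |
| $\kappa-1$ | $F_j=-F_{j-1}-\dots-F_{j-\kappa+1}$ | balance |

The indices $qj-1+\tau$, for $1\le j\le J$ and $0\le\tau\le\delta$, are distinct and less than $n$. So the instruction at step $j$ can be any chosen function of $\tau_j$.

*Step 2: registers.* Regard step $j$ as overwriting register $j\bmod\kappa$. Initially register $0$ holds $F_0$ and the others hold zero. By padding with "keep", we can apply any instruction to any register in at most $\kappa$ steps. "Copy" copies the preceding register, and "balance" makes the sum of all registers zero.

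Store data in the odd registers up to $\kappa-2$, taking $\kappa$ large enough. First copy $F_0$ into register $1$. The sequence
$$\text{copy}(i+1),\quad\text{balance}(0),\quad\text{clear}(i+1),\quad\text{balance}(i')$$
adds data register $i$ to data register $i'$. We can therefore form arbitrary linear combinations. We can also *test* $\tau_j=i$, keeping a register if this holds and clearing it otherwise.

*Step 3: the program.* Use a data register $A_{i,\sigma}$ for each letter $\sigma$ at each site $i$. Process these registers one at a time, in order of increasing $i$, as follows.

- Load $F_0$ if $i=1$, and load $\sum_{\sigma'}K_{i-1}(\sigma',\sigma)A_{i-1,\sigma'}$ otherwise.
- At two steps $j<j'$, test $\tau_j=i-1$ and then $\tau_{j'}=i$.

Associate to $(i,\sigma)$ the interval $I_{i,\sigma}=[qj+i,\ qj'+i-1]$. These intervals are nonempty, disjoint, and in program order. End with $F_J=\sum_\sigma A_{\delta,\sigma}$.

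Thus $F_J$ is $F_0$ times the sum of $G(\sigma_1,\dots,\sigma_\delta)$ over the sequences whose tests all pass. If those tests pass, (2) shows that $\beta$ has mass one in each $I_{i,\sigma_i}$, and hence none elsewhere. Conversely, for such a $\beta$ the function $c-s_c$ is nonnegative and nondecreasing, so $F_0=1$. For the two steps attached to $(i,\sigma_i)$, this function first reaches $qj$ at $c=qj+i-1$ and first reaches $qj'$ at $c=qj'+i$. So the tests pass.

Consequently $\Lambda(y_{k_1}\cdots y_{k_\delta})=G(\sigma)$ when $k_i\in I_{i,\sigma_i}$ for all $i$, and $\Lambda$ vanishes on all other monomials. After deleting zero and repeated rows and columns, the matrix of its form is $\bigoplus_IG_I$. ∎

*Proof of Proposition 2.1.* Take a polynomial-space machine deciding $\mathcal L$, with unique accepting and rejecting configurations. Let $\varphi$ be its step map, fixing halting configurations and invalid strings. Let $\varphi'$ differ only by sending the rejecting configuration to the initial one. Then $\varphi$ has one more cycle than $\varphi'$ if the input is accepted, and equally many otherwise. By Lemma 2.2, it remains to express $\operatorname{rank}G_{\rm odd}$ through $R$.

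Form $G^{(r)}$ by adding two labels from $\{1,\dots,r\}$ to each letter. Require the second label at site $i$ to equal the first at site $i+1$. Then
$$\sum_I\operatorname{rank}G^{(r)}_I=\sum_Ir^{\operatorname{cut}(I)}\operatorname{rank}G_I,$$
where $\operatorname{cut}(I)$ counts the adjacent pairs separated by $I$. This is a polynomial in $r$ whose coefficient of $r^{\delta-1}$ is $2\operatorname{rank}G_{\rm odd}$. Apply Lemma 2.3 for $r=1,\dots,\delta$, interpolate, and clear denominators. ∎

## 3. Parity sheaves and decomposition numbers

Varieties are complex, and sheaves have coefficients in $\mathbb F_p$. We ignore shifts and use total dimensions of stalks.

### Standard facts

We use parity sheaves [JMW, §§2 and 4.1] in two settings. The first is finite or affine partial flag varieties, stratified by Schubert cells. The second is equivariant sheaves on varieties of quiver representations with finitely many orbits. The theory applies there because stabilizers are connected and their reductive quotients are products of general linear groups.

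In both settings, each stratum $O$ has at most one indecomposable parity extension $\mathcal E_O$, and every parity complex is a sum of these. The restriction of $\mathcal E_O$ to an open union of strata is indecomposable or zero. If $\pi$ is proper and equivariant, with smooth source and fibres without odd cohomology, then $\pi_*\mathbb F_p$ is parity. On flag varieties, convolution preserves parity.

For a constructible complex $\mathcal F$, let $\rho_O(\mathcal F)$ be the rank of $i_O^!\mathcal F\to i_O^*\mathcal F$ on the cohomology of a stalk. We need three standard properties (compare [JMW, §3]).

**(a)** *If $\sum_O\rho_O(\mathcal F)=1$, then $\mathcal F$ is indecomposable.* Each nonzero summand contributes at a stratum open in its support.

**(b)** *For parity $\mathcal F$, the multiplicity of $\mathcal E_O$ is $\rho_O(\mathcal F)$.* Both restrictions to $O$ are sums of shifted constant sheaves. If $\rho_O(\mathcal E_{O'})\ne0$, a constant sheaf on $O$ splits off over an open union of strata in which $O$ is closed. This forces $O=O'$.

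**(c)** *Let $\pi$ be proper and equivariant with smooth source. Suppose $\pi^{-1}(O)$ is smooth, with normal bundle $\mathcal N$ and fibre $F$. Then $\rho_O(\pi_*\mathbb F_p)$ is the rank of the functional $\phi\mapsto\int_Fe(\mathcal N)\phi$.* This follows from base change, the Thom isomorphism and Poincaré duality.

We also use a theorem of McNamara and Hone–Williamson [Mc, HW]. For an irreducible variety $Z$, the indecomposable summand with full support of the direct image of $\mathbb F_p$ from a resolution is independent of the resolution. Call it $\mathcal E(Z)$.

For Schubert cells $C_x\subseteq\overline{C_w}$, the *slice* $Z$ is the intersection of $\overline{C_w}$ with the opposite cell through $x$. A neighbourhood of $x$ in $\overline{C_w}$ is $C_x\times Z$, compatibly with strata and Bott–Samelson resolutions. So $Z$ is irreducible of dimension $\dim C_w-\dim C_x$. By (a) and (b),
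$$\mathcal E_w|_Z=\mathcal E(Z).\tag{3}$$

### Transfer to a fixed characteristic

A word $\mathbf v\in\{0,\dots,H-1\}^\nu$ defines the flag $F_\ell=\langle e_j:v_j\le\ell\rangle$ in $\mathbb C^\nu$. Its orbit $C_{\mathbf v}$ under the upper triangular group has dimension $\operatorname{inv}(\mathbf v)$, the number of inversions.

For rearrangements $\mathbf x\le\mathbf w$ in Bruhat order, let $d(\mathbf x,\mathbf w)$ be the dimension of the stalk of $\mathcal E_{\mathbf w}$ at $\mathbf x$. It is the value at $1$ of the $p$-Kazhdan–Lusztig polynomial of the corresponding longest coset representatives in $S_\nu$. Define
$$\operatorname{drop}(\mathbf v)=\max_{i<j}(v_i-v_j),\qquad\lambda(\mathbf v)_j=(pH-1)(\nu-j)+v_j.$$
The partition $\lambda(\mathbf v)$ has distinct parts and polynomial size.

**Proposition 3.1.** *If $\mathbf x\le\mathbf w$ both have drop less than $p$, then $d(\mathbf x,\mathbf w)=d_p(\lambda(\mathbf x),\lambda(\mathbf w))$.*

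The length and the number of distinct letters may be arbitrarily large compared with $p$. The proof is an affine version of the interval embeddings of Woo and Yong [WY].

*Proof.* For $c\in\mathbb Z^\nu$, consider the lattice chain in $\mathbb C((z))^\nu$ whose $\ell$-th lattice is generated by the $z^me_j$ with $c_j-pm\le\ell$. Let $\mathrm{Iw}$ be the Iwahori subgroup of matrices that are lower triangular modulo $z$. It corresponds to the alcove $c_1>\dots>c_\nu>c_1-p$. For strictly decreasing $c$, counting root subgroups gives
$$\dim\mathrm{Iw}\cdot c=\sum_{i<j}\big(\lceil(c_i-c_j)/p\rceil-1\big).\tag{4}$$

Let $\lambda,\mu$ be partitions with at most $\nu$ parts, with $\mu$ $p$-regular. Put $c_j=\lambda_j+\nu-j$ and $c'_j=\mu_j+\nu-j$. Suppose $c,c'$ lie in one orbit of the affine Weyl group, acting with translations dilated by $p$. Then
$$d_p(\lambda,\mu)=(\mathsf T(\mu):\Delta(\lambda))=\sum_{\sigma\in S_\nu}\operatorname{sgn}(\sigma)\dim(\mathcal E_{c'})_{\sigma c}.\tag{5}$$
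The first equality, with a multiplicity in a tilting module for $GL_\nu$, is due to Donkin and Erdmann [Do, Er]. The second is the tilting character formula of [RW2], valid for all $p$ and all blocks. We have written its antispherical polynomials as alternating sums of stalks [RW1, Part III].

Put $c(\mathbf v)_j=pH(\nu-j)+v_j$ and $g=\operatorname{diag}(z^{H(\nu-j)})$. Embed the finite partial flag variety in the affine one by
$$\iota(F_\bullet)_\ell=g\prod_{m\in\mathbb Z}z^mF_{\ell+pm}.$$
This sends $\mathbf v$ to $c(\mathbf v)$. Conjugation by $g$ sends upper triangular matrices into $\mathrm{Iw}$, and lower unitriangular matrices into the opposite Iwahori subgroup. So $\iota$ embeds the slice for $(\mathbf x,\mathbf w)$ as a closed subvariety of the slice for $(c(\mathbf x),c(\mathbf w))$.

If $\mathbf v$ has drop less than $p$, then
$$\sum_{i<j}\lceil(v_i-v_j)/p\rceil=\operatorname{inv}(\mathbf v)-\sum_{i<j}\lfloor|v_i-v_j|/p\rfloor.$$
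The last sum depends only on the multiset of letters. By (4), the two slices have equal dimension. They are irreducible, so they coincide. By (3), the term $\sigma=1$ of (5) is $d(\mathbf x,\mathbf w)$.

The closure of the cell of $\sigma c(\mathbf x)$ contains $c(\mathbf x)$, because $c(\mathbf x)$ is dominant. If the term for $\sigma$ is nonzero, that cell therefore meets the slice. Hence $\sigma c(\mathbf x)=c(\mathbf v)$ for some $\mathbf v$. Every $c(\mathbf v)$ is strictly decreasing, so $\sigma=1$. ∎

## 4. Proof of Theorem B

Take an instance with $0\le\delta\le n$, and a power $Q>n$ of $p$. Choose $m'_c\in[1,Q]$ with $m'_c\equiv-m_c\pmod Q$. Let $b_1,\dots,b_h$ be the nondecreasing sequence in which $c$ occurs $m'_c$ times. Put $b_0=0$, $b_{h+1}=n$ and $K=hQ+n+1$.

Split $\mathbb C^\nu$ into consecutive coordinate blocks $V_0,\dots,V_{h+1}$ with $\dim V_i=K+1+b_i$. Choose initial coordinate subspaces $W_i\subset V_i$ with
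$$\dim W_0=1,\qquad\operatorname{codim}W_i=Q\quad(1\le i\le h),\qquad\dim W_{h+1}=h(Q-1)+\delta-n+1.$$
The flag $E_i=V_0\oplus\dots\oplus V_i$ corresponds to the word $\mathbf x$ with letter $i$ on block $i$.

Let $Y$ parametrize lines and planes $L_i\subset S_i\subset V_i$ with $L_i\subseteq W_i$, for all $i$. Let $\widetilde Y$ parametrize such data together with subspaces
$$E_{i-1}\oplus S_i\subseteq F_i\subseteq E_i\oplus S_{i+1},\qquad\dim F_i=\dim E_i\quad(0\le i\le h).$$
Let $\pi$ remember only $F_\bullet$. Identifying $V_i$ with $E_i/E_{i-1}$ exhibits $\widetilde Y$ as a convolution of two smooth Schubert varieties. So $\pi_*\mathbb F_p$ is parity.

**Lemma 4.1.** $\rho_{\mathbf x}(\pi_*\mathbb F_p)=R(\mathbf m,a)$.

*Proof.* The cell of $\mathbf x$ is a point. Its fibre is $Y$, with normal bundle
$$\mathcal N=\bigoplus_{i=0}^h\operatorname{Hom}(V_i/S_i,S_{i+1}).$$
The $i$-th factor of $Y$ has dimension $\dim W_i+\dim V_i-3$. It follows that $\dim Y-\operatorname{rank}\mathcal N=\delta$.

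The classes $x_i=c_1(L_i^*)$ and $y_i=c_1((S_i/L_i)^*)$ generate $H^*(Y)$, and $x_0=0$. We integrate $e(\mathcal N)\prod x_i^{\alpha_i}y_i^{\beta_i}$ from left to right, where the monomial has degree $\delta$ and $\alpha_0=0$. We ignore one overall sign and use two rules of Schubert calculus.

First, if $W_i$ has codimension $e$, the pushforward of $x_i^\alpha y_i^\beta$ to $\operatorname{Gr}(2,V_i)$ is
$$\frac{x^{e+\alpha}y^\beta-y^{e+\alpha}x^\beta}{x-y}=\sum_{j=0}^{e+\alpha-\beta-1}x^{e+\alpha-1-j}y^{\beta+j},\tag{6}$$
where $x,y$ are the Chern roots of $S_i^*$. Here $e>\delta\ge\beta$ for every $i$.

Second, multiplying by the Euler class of $\operatorname{Hom}(V_i/S_i,S_{i+1})$ and integrating over $S_i$ sends $s_\lambda(S_i^*)$ to $s_\lambda(S_{i+1}^*)$ if $\lambda_1\le\dim V_i-2$, and to zero otherwise. This is the dual Cauchy identity.

For $v>u$, encode the Schur polynomial
$$s_{(v-1,u)}=\frac{y^vx^u-x^vy^u}{y-x}$$
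by the monomial $y^vx^u$. Block $0$ produces $y^Kx^{\beta_0}$. Through block $h$, every $x$-exponent is at most $h(Q-1)+\delta<K$, and every $y$-exponent is at least $K$. So multiplication by (6) is ordinary multiplication of the encoding monomials.

Thus block $i\in[1,h]$ increases $v$ by $\beta_i+j_i$, summed over $j_i$, and discards the terms with $v>K+b_i$. The upper limit in (6) is irrelevant because $Q>n$. The last block extracts the terms with $v+\beta_{h+1}=K+n$.

Our functional is therefore the pullback, along the surjection
$$x_0\mapsto0,\quad y_0\mapsto x,\quad x_i\mapsto x,\quad y_i\mapsto y_{b_i}\quad(i\ge1),$$
of the functional of degree $\delta$ given by $x^\alpha y^\beta\mapsto\int y^\beta\prod_c(1-y_c)^{-m'_c}$. This equals (1), since $(1-y_c)^Q=1-y_c^Q$ and $Q>n$. Now apply (c). ∎

Every flag in the image of $\pi$ satisfies $E_{i-1}\subseteq F_i\subseteq E_{i+1}$. The words satisfying these closed conditions have letters in $[i-1,i+1]$ on block $i$. So they have drop at most $2<p$.

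Let $\chi(\mathbf v)$ be the stalk dimension of $\pi_*\mathbb F_p$ at such a word. By parity it is the Euler characteristic of the fibre, which is its number of torus-fixed points. These are the masks: choices of coordinate subspaces $L_i,S_i$ satisfying the inclusions. Hence $\chi\in\#\mathsf P$.

By (b), $\chi(\mathbf v)=\sum_{\mathbf w\ge\mathbf v}d(\mathbf v,\mathbf w)\rho_{\mathbf w}$. Invert this unitriangular system, as in [PR]:
$$R(\mathbf m,a)=\sum_{\mathbf x=\mathbf v_0<\dots<\mathbf v_l}(-1)^l\,d(\mathbf v_0,\mathbf v_1)\cdots d(\mathbf v_{l-1},\mathbf v_l)\,\chi(\mathbf v_l).$$
The chains have length at most $\nu^2$. Every factor $d$ is a value of $d_p$, by Proposition 3.1.

If $d_p\in\mathsf{GapP}$, the expression in Proposition 2.1 is therefore in $\mathsf{GapP}$, and its positivity is in $\mathsf{PP}$. If $d_p$ is computable in polynomial time with an oracle $C\in\mathsf{CH}$, the same argument gives $\mathsf{PSPACE}\subseteq\mathsf{PP}^C\subseteq\mathsf{CH}$. This proves Theorem B. ∎

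## 5. A polynomial-time reduction

The inversion above has exponentially many terms. We now construct a resolution for which the subtraction takes polynomial time, at the price of words of drop $3$.

### The ladder

Take an instance with $n\ge1$. Since $N>n$, we have $R(\mathbf m,0)=0$, so assume $a\ge1$. Let $b_1,\dots,b_N$ be the nondecreasing sequence in which $c$ occurs $m_c$ times, and put $b_0=0$.

For $1\le i\le N$, take spaces with $\dim U_i=a+1$ and $\dim V_i=b_i+1$. Consider arrows
$$f_i:U_i\to U_{i+1},\qquad g_i:V_i\to V_{i+1},\qquad r_i:U_i\to V_i.$$
Arrows whose source or target does not exist are read as zero. Let $X$ be the variety on which all composites of two arrows vanish, and
$$\operatorname{rank}(f_i,r_i)\le1,\qquad\operatorname{rank}(r_i,g_{i-1})\le1.$$
Here $(f_i,r_i)$ is the total map out of $U_i$, and $(r_i,g_{i-1})$ is the total map into $V_i$.

Let $Y$ parametrize hyperplanes $H_i\subset U_i$ and lines $L_i\subset V_i$. Let $\widetilde X$ be the vector bundle over $Y$ of maps
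$$f_i:U_i/H_i\to H_{i+1},\qquad g_i:V_i/L_i\to L_{i+1},\qquad r_i:U_i/H_i\to L_i.$$
The natural map $\pi:\widetilde X\to X$ is a resolution.

The orbits of $\prod GL(U_i)\times\prod GL(V_i)$ on $X$ are the sets $O_T$ on which exactly the arrows in $T$ are nonzero. Indeed, after fixing the $H_i$ and $L_i$, one normalizes the $r_i$ by scaling $L_i$, and then the $f_i$ and $g_i$ using $GL(H_{i+1})$ and $GL(V_i/L_i)$.

The fibre $F_T$ over a point of $O_T$ is a product of projective spaces:

- $H_i$ is determined if $f_i$ or $r_i$ is in $T$. Otherwise it is any hyperplane containing $\operatorname{im}f_{i-1}$.
- $L_i$ is determined if $r_i$ or $g_{i-1}$ is in $T$. Otherwise it is any line in $\ker g_i$.

Keep only the arrows in $T$, and replace each undetermined $H_i$ by $U_i$ and each undetermined $L_i$ by $0$. This resolves $\overline{O_T}$, again with products of projective spaces as fibres. So the parity sheaf $\mathcal E_T$ exists, and by (a) and (b) it is $\mathcal E(\overline{O_T})$.

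Let $d_T$ be its stalk dimension at the origin. The closure $\overline{O_T}$ is a product over the connected components of $T$, and $\rho$ is multiplicative under external products. So $d_T$ is multiplicative over components. Writing $\rho_T=\rho_{O_T}(\pi_*\mathbb F_p)$, we have
$$(a+1)^N\prod_i(b_i+1)=\sum_T\rho_Td_T.\tag{7}$$

Call $T$ *saturated* if $f_i,g_{i-1}\in T$ implies $r_i\in T$.

**Lemma 5.1.** *For saturated $T$, one can compute in polynomial time words $\mathbf x\le\mathbf w$ of drop at most $3$, with $|x_j-w_j|\le2$ for all $j$, such that $d_T=d(\mathbf x,\mathbf w)$.*

*Proof.* Order the blocks as $U_1,V_1,U_2,V_2,\dots$, and let $E_t$ be the sum of the first $t$ blocks. Let $\mathbf x$ have letter $i$ on $U_i$ and letter $i+2$ on $V_i$. The opposite cell through $\mathbf x$ consists of the flags $F_\bullet=(1+A)\mathbf x$, where $A$ maps each block to later blocks with larger letters.

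Fix $t$ and $\ell$. Define three sums of blocks:

- $\mathsf a$: position at most $t$ and letter at most $\ell$;
- $\mathsf b$: position greater than $t$ and letter at most $\ell$;
- $\mathsf c$: position greater than $t$ and letter greater than $\ell$.

Gaussian elimination gives $\dim(F_\ell\cap E_t)=\dim\mathsf a-\operatorname{rank}C_{t,\ell}$, where
$$C_{t,\ell}=A_{\mathsf{ca}}-A_{\mathsf{cb}}(1+A_{\mathsf{bb}})^{-1}A_{\mathsf{ba}}.$$
Impose the following conditions in turn, for all $i$.

1. $C_{2i-1,i-1}=0$. Here $\mathsf b=0$, so $U_{i-1}$ maps only to $V_{i-1}$ and $U_i$.
2. $C_{2i,i+1}=0$. Here $\mathsf b=U_{i+1}$. So $V_{i-1}$ maps only to $V_i$, and $(f_{i+1},r_{i+1})f_i=0$.
3. $C_{2i-1,i+2}=0$. This now says $g_i(r_i,g_{i-1})=0$.

Conversely, if $A$ consists of arrows $f,g,r$ with zero composites, the only possibly nonzero matrices $C_{t,\ell}$ are
$$C_{2i-1,i}=(f_i,r_i),\quad C_{2i,i}=f_i,\quad C_{2i-1,i+1}=(r_i,g_{i-1}),\quad C_{2i,i+2}=g_i.\tag{8}$$

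Bound every $\operatorname{rank}C_{t,\ell}$ by its value on $O_T$. Because $T$ is saturated, these bounds force all arrows outside $T$ to vanish. So they cut out exactly $\overline{O_T}$.

These bounds also define a Schubert variety $\overline{C_{\mathbf w}}$. The word $\mathbf w$ is weakly decreasing on each block. Its number of letters at most $\ell$ in the first $t$ blocks is that of $\mathbf x$ minus $\operatorname{rank}C_{t,\ell}$. Thus $\overline{O_T}$ is a slice, and (3) gives $d_T=d(\mathbf x,\mathbf w)$.

By (8), the letters of $\mathbf w$ lie in $[i-1,i+2]$ on $U_i$ and in $[i,i+3]$ on $V_i$. This gives both bounds. ∎

### The terms that occur

Put $x_i=c_1((U_i/H_i)^*)$ and $y_i=c_1(L_i^*)$. Up to sign, the summands of $\widetilde X$ have Euler classes
$$e(f_i)=h_a(x_i,x_{i+1}),\qquad e(g_i)=h_{b_i}(y_i,y_{i+1}),\qquad e(r_i)=x_i-y_i,$$
where $h_b(y,y')=\sum_{j=0}^by^j(y')^{b-j}$. Let $e_T$ be the product of these classes over the arrows outside $T$. By (c), $\rho_T$ is the rank of $\phi\mapsto\int_{F_T}e_T\phi$. We will use
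$$\int_{\mathbb P^b}y^s\,h_b(y,y')=\begin{cases}(y')^s&s\le b,\\0&s>b.\end{cases}\tag{9}$$

A *head* $\eta$ with indices $1\le k\le j\le N$ is a set of arrows of one of two kinds:

1. $\{r_1,\dots,r_k,\ f_1,\dots,f_{k-1},\ g_1,\dots,g_{j-1}\}$, with or without $f_k$;
2. $\{r_1,\dots,r_{k-1},\ f_1,\dots,f_k,\ g_1,\dots,g_{k-2}\}$, where $b_k>b_{k-1}$ and $j=k$.

A *string* is a set $\{g_r,\dots,g_{s-1}\}$ with $r<s$. Heads and strings are saturated, and there are $O(N^2)$ of them.

**Lemma 5.2.** *If $\rho_T\ne0$, then $T$ consists of arrows $g_i$ only, or of a head together with some arrows $g_i$ with $i>j$.*

*Proof.* Suppose $T$ contains some $f_k$ or $r_k$, and take the largest such $k$. If $f_i\in T$, then $x_i=0$ on $F_T$. In all cases $(x_i-x_{i+1})e(f_i)=0$. Since $x_k=0$, downward induction shows that every $x_i$ with $i\le k$ annihilates $\prod_{f_l\notin T}e(f_l)$. So in $e_T$ we may replace $e(r_i)$ by $-y_i$ for $i\le k$.

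Suppose $i\le k$ is minimal with $r_i\notin T$. Then $y_i\ne0$, so $g_{i-1}\notin T$. For $i>1$ we have $y_{i-1}=0$. Hence $e_T$ contains the factor $y_i^{b_{i-1}+1}$, also when $i=1$. This forces $b_i=b_{i-1}+1$ and $g_i\notin T$.

Since all $m_c\ge2$, we have $b_{i+1}=b_i$. Also $y_i^{b_i}e(g_i)=y_i^{b_i}y_{i+1}^{b_i}$. If $i<k$, then either $r_{i+1}\in T$ and $y_{i+1}=0$, or $e_T$ contains one more factor $y_{i+1}$. Both give $e_T=0$. So $i=k$.

Finally, $e(f_i)=0$ if $H_i$ and $H_{i+1}$ are both determined, and $e(g_i)=0$ if $L_i$ and $L_{i+1}$ are both determined. Such arrows must lie in $T$. This leaves the two kinds of head. ∎

### Summing the terms

Consider the $\mathbb F_p[x]$-valued form
$$(\phi,\psi)\mapsto\int\phi\psi\prod_c(x-y_c)^{m_c}$$
on polynomials of $y$-degree at most $n$. Let $x^{s_1},x^{s_2},\dots$ be its nonzero elementary divisors over $\mathbb F_p[[x]]$. Put $P_{\mathbf m}(t)=\sum_it^{s_i}$, with $P_\varnothing=1$. These polynomials multiply under tensor products of forms. Writing $\langle P\rangle_a=[t^a]\,P(t)/(1-t)^2$, we have
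$$R(\mathbf m,a)=\sum_i\max(a+1-s_i,0)=\langle P_{\mathbf m}\rangle_a.\tag{10}$$
In particular, $R(\mathbf m,0),\dots,R(\mathbf m,a)$ determine $P_{\mathbf m}$ modulo $t^{a+1}$.

Let $T$ have the form in Lemma 5.2, with $k=j=0$ if it has no head. We compute $\rho_T$.

Integrate the $x_i$ from right to left using (9). This identifies all $x_i$ with $i>k$ with one variable $x$, and extracts the coefficient of $x^{a'}$. Here $a'=a$ if there is no head. For a head $\eta$, we have $a'=a_\eta$, where $a_\eta=a-1$ if $f_k\in\eta$ and $a_\eta=0$ otherwise.

Each $i>k$ for which $L_i$ is determined contributes a factor $e(r_i)=x$. The remaining indices $i>k$ form maximal intervals $[l,r]$, which we call *gaps*. At the left end of a gap there is a factor $y_l^{b_{l-1}}$. This also holds after a head of the second kind, once $y_k$ has been integrated. At the right end, $L_r$ ranges over $\mathbb P^{b_r-\epsilon}$, where $\epsilon=1$ if $r<N$ and $\epsilon=0$ if $r=N$.

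For $l\le i\le r$, put
$$b'_i=\min(b_i,b_r-\epsilon)-b_{l-1}.$$
By (9), integration against the $g$-classes of the gap sends $y^\gamma$ to $1$ if $\gamma_l+\dots+\gamma_i\le b'_i$ for all $i$, with equality at $r$. It sends other monomials to $0$.

If $b'_r<0$, the gap's form is zero, and we put $P_{[l,r]}=0$. Otherwise $b'$ consists of some number $z$ of zeros, followed by positive values with multiplicities $\mathbf m'$, all at least $2$. Including the factors $x-y_i$, the gap's form then has polynomial
$$P_{[l,r]}=t^zP_{\mathbf m'}.$$

Distinct gaps involve distinct $y$-variables, so their forms are tensored over $\mathbb F_p[x]$. Hence
$$\rho_T=\Big\langle t^{\#\{i>k\,:\,L_i\text{ determined}\}}\prod_{\text{gaps}}P_{[l,r]}\Big\rangle_{a'}.$$

We sum over the strings by locating the first one. Put $Z_N=1$, and for $0\le j<N$ put
$$Z_j=P_{[j+1,N]}+\sum_{j<r<s\le N}P_{[j+1,r]}\;t^{s-r}\,d_{\{g_r,\dots,g_{s-1}\}}\,Z_s.$$
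By multiplicativity of $d_T$, equation (7) becomes
$$(a+1)^N\prod_i(b_i+1)=\langle Z_0\rangle_a+\sum_{\text{heads }\eta}d_\eta\,\langle t^{j-k}Z_j\rangle_{a_\eta}.\tag{11}$$

The term $\langle P_{[1,N]}\rangle_a=R(\mathbf m,a)$ occurs exactly once in (11). All other polynomials $P_{[l,r]}$ come from proper subintervals, hence from sequences $\mathbf m'$ of smaller sum. They are needed only modulo $t^{a+1}$.

Every nonempty sequence arising in this recursion, at any depth, is a consecutive subsequence of the original $\mathbf m$, possibly empty, followed by one integer at most $N$. There are $O(N^3)$ such sequences. Process them in order of increasing sum, using (10) and (11) for each parameter $1,\dots,a$. All numbers have polynomially many bits.

This computes $R(\mathbf m,a)$ in polynomial time from values $d_T$ for heads and strings. By Lemma 5.1 these are values of $p$-Kazhdan–Lusztig polynomials. Proposition 2.1 now proves **Theorem C**. For $p\ge5$ the words have drop less than $p$, so Proposition 3.1 proves the hardness in **Theorem A**. ∎

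**Example.** For $\mathbf m=(2)$ and $a=1$, the variety $X$ is the Kashiwara–Saito singularity [KS]. Here $\delta=0$ and $\Lambda(1)=-2$. Equation (11) reads $16=R+d$, where $d$ is the stalk dimension of $\mathcal E(X)$ at the origin. So $d=15$ for odd $p$ and $d=16$ for $p=2$, which recovers the known $2$-torsion.

## 6. The polynomial-space upper bound

Let $r=|\lambda|$, and let $L_1,\dots,L_r$ be the Jucys–Murphy elements of $\mathbb F_pS_r$. Choose $s$ minimal with $p^s\ge r!$. For $\mathbf i\in\mathbb F_p^r$, the projection onto the generalized eigenspace is
$$e(\mathbf i)=\prod_j\big(1-(L_j-i_j)^{(p-1)p^s}\big).$$
The dimension of $e(\mathbf i)D^\mu$ is the rank of the matrix $(\langle e(\mathbf i)e_t,e_{t'}\rangle)$ on standard polytabloids of shape $\mu$. The dimension of $e(\mathbf i)S^\lambda$ is the number of standard tableaux of shape $\lambda$ with residue sequence $\mathbf i$.

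The formal characters of simple modules are linearly independent [K2, Chapter 5]. So the numbers $d_p(\lambda,\mu)$ are the unique rational solution of
$$\dim e(\mathbf i)S^\lambda=\sum_\mu d_p(\lambda,\mu)\dim e(\mathbf i)D^\mu\qquad(\mathbf i\in\mathbb F_p^r).$$

All matrices have size $2^{r^{O(1)}}$. Iterated products, ranks and rational linear systems can be computed in space polylogarithmic in their size [BGH, Mu]. We compose a fixed number of such computations, recomputing entries when needed. This uses space $r^{O(1)}$ for every fixed $p$ and completes the proof of Theorem A. ∎
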